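\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{dfn*}{Definition}
\newtheorem*{pb}{Cost--Betti problem in degree $k$}

\newcommand{\bn}{\mathbb N}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\ff}{\mathbb F}
\newcommand{\cd}{\mathcal D}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cost}{Cost}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Higher costs of virtually special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
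Gaboriau's Morse inequalities bound the size of a highly connected complex over a probability measure preserving action in terms of the $\ell^2$-Betti numbers of the group. In degree one this is the inequality between cost and first $\ell^2$-Betti number. We show that in every degree $k\geq 2$ there are groups for which no action comes close to equality. For virtually special groups and $k\geq 3$ we compute the optimal value, and it involves the $\ell^2$-Betti numbers in all characteristics. The main tool is a rank function, over any field, on the crossed product of an arbitrary measure preserving action of a right-angled Artin group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Suppose that an infinite countable group $\Gamma$ acts freely on a standard probability space $(X,\mu)$ and preserves the measure (a free p.m.p.\ action). A \emph{complex over} $X$ is a measurable and equivariant family $\Sigma=(\Sigma_x)_{x\in X}$ of simplicial complexes which admits a measurable fundamental domain. It has an average number $\alpha_i(\Sigma)$ of $i$-simplices per point. The cost of the action \cite{Gab00} measures how small $\Sigma$ can be if its fibers are connected, and one can ask for higher connectivity instead.

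\begin{dfn*}
For $k\geq 1$ the \emph{$k$-cost} of the action is
\[\cost_k(\Gamma\curvearrowright X):=\inf_\Sigma\ \sum_{i=0}^k(-1)^{k-i}\alpha_i(\Sigma),\]
where $\Sigma$ runs over the complexes with $(k-1)$-connected fibers for which $\alpha_0,\dots,\alpha_k$ are finite. The \emph{$k$-cost of the group}, $\cost_k(\Gamma)$, is the infimum over all free p.m.p.\ actions.
\end{dfn*}

Thus $\cost_1$ is the usual cost minus one, and $1-\cost_2$ is a measured version of the deficiency. The Morse inequalities of Gaboriau \cite{Gab02} give
\begin{equation}\label{eq:morse}
\cost_k(\Gamma)\geq \beta_k(\Gamma)-\beta_{k-1}(\Gamma)+\dots+(-1)^k\beta_0(\Gamma),
\end{equation}
where $\beta_i$ is the $i$-th $\ell^2$-Betti number. For $k=1$ Gaboriau asked whether this inequality can be strict. Our subject is the same question in the other degrees.

\begin{pb}
Let $\Gamma$ be a group of type $F_{k+1}$. Is \eqref{eq:morse} an equality? If it is not, what is the value of $\cost_k(\Gamma)$?
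\end{pb}

Much is known about particular actions. A profinite action describes a tower of finite covers, and for such towers the growth of the deficiency was studied by Kar and Nikolov \cite{KN}. In a finite cover the number of cells is bounded below by the homology with any coefficients. Avramidi, Okun and Schreve \cite{AOS21,AOS24} discovered that the mod $p$ homology of right-angled Artin groups and of graph products can grow faster than the rational homology. Li, L\"oh, Moraschini, Sauer and Uschold \cite{LLMSU} introduced a chain-level relative of the $k$-cost, the measured embedding dimension. They bounded it below by the $\ell^2$-Betti numbers for all actions, and by the homology gradients for profinite actions.

These results do not decide the problem. Passing to an extension of an action can only decrease the $k$-cost, so a lower bound for profinite actions says nothing about the infimum. Moreover, a general action does not come with finite models in which one could count modulo $p$. As far as we know, the lower bounds available for all actions of a group were those given by von Neumann dimension.

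We show that the first question has a negative answer in every degree other than one.

\begin{thm*}[Corollary \ref{crl:raag}]
For all $k\geq 2$ and $r\geq 1$ there is a right-angled Artin group, all of whose $\ell^2$-Betti numbers vanish, such that each of its free p.m.p.\ actions has $k$-cost at least $r$.
\end{thm*}

We also answer the second question for a large class of groups. We call a group \emph{virtually special} if it has a finite index subgroup which embeds in a finitely generated right-angled Artin group. Such a group has $\ell^2$-Betti numbers $\beta_i(\Gamma;\ff)$ over every field $\ff$, and $\beta_i(\Gamma;\bq)=\beta_i(\Gamma)$; see Section \ref{sec:reminders}. Put
\[\chi_k(\Gamma;\ff):=\sum_{i=0}^k(-1)^{k-i}\beta_i(\Gamma;\ff).\]

\begin{thm*}[Theorems \ref{thm:lower} and \ref{thm:equality}]
Let $k\geq1$ and let $\Gamma$ be an infinite virtually special group of type $F_{k+1}$. Then
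\[\cost_k(\Gamma)\geq\max_\ff\chi_k(\Gamma;\ff),\]
where $\ff$ runs over the prime fields. If $k\geq 3$, then equality holds, and the infimum defining $\cost_k(\Gamma)$ is attained by the action on the profinite completion.
\end{thm*}

For $k=2$ we only prove the inequality, and we do not settle the original problem for $k=1$.

The \emph{ergodic dimension} of $\Gamma$ is the least dimension of a complex with contractible fibers over a free p.m.p.\ action \cite{Gab02}. It is usually bounded below by exhibiting a subgroup with a nonzero $\ell^2$-Betti number, and such a bound can never exceed the rational cohomological dimension. Our method does not have this limitation.

\begin{thm*}[Corollary \ref{crl:hyp}]
There is a hyperbolic group of rational cohomological dimension at most $2$ and of ergodic dimension $3$. For this group \eqref{eq:morse} is strict in degree $2$.
\end{thm*}

\subsection*{Rank functions for arbitrary actions}
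All the lower bounds come from a substitute for von Neumann dimension in positive characteristic. Let $S(X,\ff)$ be the ring of measurable functions $X\to\ff$ with finitely many values, up to null sets.

\begin{thm*}[Theorem \ref{thm:rank}]
Let $H$ be a subgroup of a finitely generated right-angled Artin group and let $\ff$ be a field. For every p.m.p.\ action of $H$ on $(X,\mu)$, the crossed product $S(X,\ff)\rtimes H$ has a Sylvester rank function such that $\rk(1_Y)=\mu(Y)$ for all measurable $Y\subseteq X$.
\end{thm*}

The action is not assumed to be sofic.

\subsection*{Sketch of the proofs}
A right-angled Artin group is an iterated semidirect product of free groups, in which the later factors permute a basis of each earlier one. So it is enough to extend an invariant rank function from a ring $R$ to its crossed product by a free group with basis $S$, by a formula which is symmetric in $S$. The rank function on $R$ gives a lattice of ``subspaces'' of each free module, with a modular length $\ell$. We define the rank of a matrix over the crossed product as the infimum of
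\[\ell(U)-\sum_{s\in S}\ell(U\cap sU)\]
over the subspaces $U$ which contain its rows. This expression is the linear form of the one in Bowen's $f$-invariant \cite{Bow}, and the infimum is modelled on the inner rank of Cohn \cite{Cohn}.

A rank function on the crossed product gives Morse inequalities in the usual way. The ranks of the boundary maps of the group appear in these inequalities. We estimate them with the theorem of Kielak \cite{Kie} and Fisher \cite{Fis}, by which a matrix that is invertible over the division ring of the group becomes invertible over a Novikov ring of a finite index subgroup.

The same theorem gives the upper bound. For $k\geq 3$ we must generate the $(k-1)$-st homotopy group of a skeleton with few elements. The argument of Forster and Swan \cite{Swa} produces almost the right number of elements which generate it over all the division rings at once. The remaining quotient needs only boundedly many generators along a tower of cyclic covers.

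\section{Rank functions on crossed products}

Rings are unital, and matrices act on row vectors from the right.

\begin{dfn}
A (Sylvester) \emph{rank function} on a ring $R$ assigns a number $\rk(A)\geq 0$ to each matrix $A$ over $R$ in such a way that
\begin{enumerate}
\item[(R1)] zero matrices have rank $0$ and $\rk(1)=1$;
\item[(R2)] $\rk(AB)\leq\min\{\rk A,\rk B\}$;
\item[(R3)] $\rk(A\oplus B)=\rk A+\rk B$;
\item[(R4)] $\rk\left(\begin{smallmatrix}A&C\\0&B\end{smallmatrix}\right)\geq\rk A+\rk B$.
\end{enumerate}
\end{dfn}

We use the following standard consequences; see \cite{Mal} and \cite[Chapter 7]{Sch}. First,
\begin{equation}\label{eq:sylv}
\rk(A+A')\leq\rk A+\rk A',\qquad \rk A+\rk B\leq\rk(AB)+m,
\end{equation}
where $m$ is the number of columns of $A$. Second, the formula $d(R^n/AR^m):=n-\rk A$ defines an isomorphism invariant of finitely presented right modules. It is additive on direct sums, and $d(M)\leq d(M')+d(M'')$ whenever $M'\to M\to M''\to0$ is exact.

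\subsection{Subspaces}
The function $d$ need not be additive on short exact sequences. Following Crawley-Boevey \cite{CB}, we repair this by passing to functors.

Consider the additive functors from finitely presented right $R$-modules to abelian groups. Such a functor $G$ is \emph{coherent} if it is the cokernel of a map between representable functors. By Yoneda's lemma there is then an exact sequence $M'\to M\to M''\to 0$ which induces a projective resolution
\[0\to\Hom(M'',-)\to\Hom(M,-)\to\Hom(M',-)\to G\to0.\]
Kernels, images and cokernels of maps between coherent functors are coherent \cite{Aus}. Set
\[\ell(G):=d(M')-d(M)+d(M'')\geq0.\]
By Schanuel's lemma this number does not depend on the resolution, and by the horseshoe lemma $\ell$ is additive on short exact sequences.

\begin{dfn}
A \emph{subspace} of a free left $R$-module $N$ is a coherent subfunctor of $-\otimes_RN$.
\end{dfn}

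Each subspace lies in a summand spanned by finitely many basis vectors. Let $\varphi\colon N\to N'$ be a linear map of free modules. We also write $\varphi$ for the induced map of functors, and $\ker\varphi$ always denotes the kernel of the latter. If $U,V$ are subspaces of $N$, then $U+V$, $U\cap V$, $\varphi U$ and $U\cap\ker\varphi$ are subspaces, and
\begin{equation}\label{eq:modular}
\ell(U+V)+\ell(U\cap V)=\ell(U)+\ell(V),\qquad \ell(U)=\ell(U\cap\ker\varphi)+\ell(\varphi U).
\end{equation}
A list $A$ of $n$ elements of $N$ defines a map $R^n\to N$. The image of the induced map of functors is a subspace, denoted by $[A]$. If $A$ is the list of rows of an $n\times m$ matrix over $R$, then the kernel of this map is $\Hom(R^n/AR^m,-)$, and so $\ell([A])=\rk A$.

Finally, let $\sigma$ be an automorphism of $R$ which preserves $\rk$, and let $s\colon N\to N$ be a $\sigma$-semilinear bijection. Write $M_\sigma$ for $M$ with the action $a\cdot r=a\sigma(r)$. Then $a\otimes x\mapsto a\otimes sx$ is an isomorphism $M_\sigma\otimes N\to M\otimes N$, and we let $(sU)(M)$ be the image of $U(M_\sigma)$. Since $d(M_\sigma)=d(M)$, the map $U\mapsto sU$ is an automorphism of the lattice of subspaces which preserves $\ell$. It is compatible with composition and satisfies $s[A]=[sA]$. If a linear map $\varphi$ intertwines two such bijections, then $\varphi(sU)=s(\varphi U)$ and $sU\cap\ker\varphi=s(U\cap\ker\varphi)$.

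\subsection{Free groups}
Let $\Phi$ be a free group with a countable basis $S$, acting on $R$ by automorphisms which preserve $\rk$. Put $E:=R\rtimes\Phi$. The left $R$-module $E^m=\bigoplus_{g\in\Phi}gR^m$ is free, and left multiplication by an element of $\Phi$ is semilinear. For a subspace $U$ of $E^m$ set
\[f(U):=\ell(U)-\sum_{s\in S}\ell(U\cap sU).\]
Since $U$ lies in finitely many of the summands $gR^m$, all but finitely many terms of the sum vanish.

\begin{lem}\label{lem:f}
Let $U$ be a subspace of $E^m$.
\begin{enumerate}
\item For every $s\in S$ we have $f(U+s^{\pm1}U)\leq f(U)$.
\item If $V\subseteq U$ is a subspace of the summand $R^m$, then $f(U)\geq\ell(V)$. In particular $f(U)\geq0$.
\item If $\varphi\colon E^m\to E^{m'}$ is $E$-linear, then $f(U)\geq f(U\cap\ker\varphi)+f(\varphi U)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the analogue of the monotonicity under splittings in \cite{Bow}. Put $U':=U+s^{\pm1}U$. Then $\ell(U')=2\ell(U)-\ell(U\cap sU)$, and $U'\cap sU'$ contains $sU$ or $U$, according to the sign. Hence
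\[\ell(U')-\ell(U'\cap sU')\leq\ell(U)-\ell(U\cap sU).\]
For every other $t\in S$ we have $\ell(U'\cap tU')\geq\ell(U\cap tU)$.

(2) Fix a left-invariant total order on $\Phi$. For a subspace $W$ and $g\in\Phi$, let $W_g$ be the projection to $gR^m$ of $W\cap\bigoplus_{h\leq g}hR^m$. These are the graded pieces of a finite filtration of $W$, so $\ell(W)=\sum_g\ell(W_g)$. Since the order is invariant, $(sW)_g=s(W_{s^{-1}g})$. Putting $a_g:=\ell(U_g)$ we obtain
\[f(U)\geq\sum_{g\in\Phi}a_g-\sum_{s\in S}\sum_{g\in\Phi}\min\{a_g,a_{s^{-1}g}\}.\]
The pairs $\{g,s^{-1}g\}$ are the edges of a tree on $\Phi$, each listed once. Sending an edge to its endpoint farther from $1$ is a bijection onto $\Phi\setminus\{1\}$. So the double sum is at most $\sum_{g\neq1}a_g$, and $f(U)\geq a_1\geq\ell(V)$.

(3) Put $K:=U\cap\ker\varphi$. We have $\ell(U)=\ell(K)+\ell(\varphi U)$. Moreover $U\cap sU\cap\ker\varphi=K\cap sK$ and $\varphi(U\cap sU)\subseteq\varphi U\cap s\varphi U$. Hence \eqref{eq:modular} gives
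\[\ell(U\cap sU)\leq\ell(K\cap sK)+\ell(\varphi U\cap s\varphi U),\]
and it remains to sum over $s$.
\end{proof}

\begin{prop}\label{prop:free}
For a matrix $A$ over $E$ put $\rho(A):=\inf\{f(U)\colon U\supseteq[A]\}$. Then $\rho$ is a rank function on $E$ which extends $\rk$. It is invariant under every automorphism of $E$ which preserves $R$, the function $\rk$ and the set $S$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:f}(2) we have $\rho\geq0$. If $A$ has entries in $R$, the same statement gives $\rho(A)\geq\rk A$, and the choice $U=[A]$ gives equality. In particular (R1) holds.

Let $U\supseteq[A]$. Right multiplication by a matrix $B$ is an $E$-linear map $\varphi$ with $\varphi U\supseteq[AB]$, and $f(\varphi U)\leq f(U)$ by parts (2) and (3) of the lemma. So $\rho(AB)\leq\rho(A)$. On the other side, $[BA]\subseteq\sum_{g\in T}gU$, where $T$ is the finite set of group elements occurring in $B$. Finitely many steps of the form $U\mapsto U+s^{\pm1}U$ lead from $U$ to a subspace containing this sum. So $\rho(BA)\leq\rho(A)$ by part (1), and (R2) follows.

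Suppose that $U$ contains the rows of the matrix in (R4), and let $\varphi$ be the projection to the first block of coordinates. Then $\varphi U\supseteq[A]$, while $U\cap\ker\varphi$ is a subspace of the second block containing $[B]$. Part (3) gives (R4). It also gives (R3), because $f(U\oplus U')=f(U)+f(U')$.

An automorphism $\theta$ as in the statement acts semilinearly on $E^m$. It satisfies $\theta[A]=[\theta A]$ and $\theta(sU)=\theta(s)\theta(U)$. Hence it preserves $f$, and therefore $\rho$.
\end{proof}

\subsection{Right-angled Artin groups}
The right-angled Artin group $A_L$ of a finite flag complex $L$ is generated by the vertices of $L$, subject to the relations that adjacent vertices commute.

\begin{thm}\label{thm:rank}
Let $H\leq A_L$ and let $\ff$ be a field. For every p.m.p.\ action of $H$ on $(X,\mu)$ there is a rank function on $S(X,\ff)\rtimes H$ such that $\rk(1_Y)=\mu(Y)$ for all measurable $Y\subseteq X$.
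\end{thm}

\begin{proof}
The $H$-space $X$ is a factor of the co-induced action of $A_L$ on $X^{A_L/H}$. So our ring is a subring of the crossed product of that action, and we may assume that $H=A_L$.

Let $v_1,\dots,v_n$ be the vertices and put $A_j:=\langle v_{j+1},\dots,v_n\rangle$. The group $A_{j-1}$ is obtained from $A_j$ by adding a generator $v_j$ which centralizes a subgroup $C_j\leq A_j$. Comparing presentations, we see that
\[A_{j-1}=\Phi_j\rtimes A_j,\]
where $\Phi_j$ is free on the conjugates $av_ja^{-1}$ with $a\in A_j/C_j$. The group $A_j$ permutes this basis.

Put $R_0:=S(X,\ff)$ and $R_j:=R_{j-1}\rtimes\Phi_j$. This is a subring of $R_0\rtimes A_L$ normalized by $A_j$, and $R_n=R_0\rtimes A_L$. On $R_0$ the formula $\rk A:=\int_X\operatorname{rank}A(x)\,d\mu(x)$ defines an $A_0$-invariant rank function. Suppose that it has been extended to an $A_{j-1}$-invariant rank function on $R_{j-1}$. Proposition \ref{prop:free} extends it to $R_j$. Conjugation by an element of $A_j$ preserves $R_{j-1}$, its rank function and the basis of $\Phi_j$, so the extension is $A_j$-invariant. The theorem follows by induction.
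\end{proof}

\section{Complexes over a probability space}

From now on $\ff$ is a prime field. Let a countable group $H$ act freely on $(X,\mu)$ preserving the measure. Null sets are neglected throughout.

\begin{dfn}
An \emph{$H$-set over} $X$ is a standard Borel $H$-space $\Omega$ which has a Borel fundamental domain $\Omega^0$, together with an equivariant Borel map $\Omega\to X$ with countable fibers $\Omega_x$. Its \emph{size} is
\[|\Omega|:=\int_X\#(\Omega^0\cap\Omega_x)\,d\mu(x).\]
A \emph{complex over} $X$ is an $H$-set over $X$ with a Borel and invariant structure of simplicial complex $\Sigma_x$ on each fiber. Its $i$-simplices form an $H$-set over $X$, whose size is $\alpha_i(\Sigma)$.
\end{dfn}

These are the simplicial complexes of \cite{Gab02} for the orbit equivalence relation. The size does not depend on the fundamental domain. It is unchanged when we pull back to an extension of $X$, and it is multiplied by the index when we restrict to a finite index subgroup. Since $H$ acts freely on $X$, the simplices can be oriented invariantly.

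\subsection{Ranks of morphisms}
Write $\ff[\Omega]$ for the family of vector spaces with bases $\Omega_x$. A \emph{morphism} $\ff[\Omega]\to\ff[\Omega']$ is a measurable and equivariant family of linear maps. Morphisms have the following \emph{lifting property}. If $\varphi$ and $\psi$ have the same target and the image of $\varphi_x$ is contained in that of $\psi_x$ for all $x$, then $\varphi=\psi\circ\lambda$ for some morphism $\lambda$. Indeed the vector spaces are countable, so preimages can be chosen measurably on a fundamental domain.

Fix a rank function on $R:=S(X,\ff)\rtimes H$ with $\rk(1_Y)=\mu(Y)$. We extend it to morphisms by approximation, as is done in characteristic zero in \cite{Thom}. The module $R^n$ consists of the sections of $\ff[X\times H\times\{1,\dots,n\}]$ with finitely many values, so each matrix over $R$ defines a morphism. By cutting a fundamental domain into pieces which inject into $X$, we fix for each $\Omega$ an embedding in $X\times H\times\bn$.

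Suppose that $|\Omega|<\infty$ and let $\varphi$ be a morphism defined on $\ff[\Omega]$. There are invariant subsets $\Omega_1\subseteq\Omega$, with $|\Omega\setminus\Omega_1|$ arbitrarily small, such that the restriction of $\varphi$ to $\Omega_1$, extended by zero, is given by a finite matrix over $R$. We call these matrices the \emph{truncations} of $\varphi$. If two matrices agree outside an invariant set of size $\varepsilon$, then their difference factors through a diagonal idempotent of rank $\varepsilon$, and so their ranks differ by at most $\varepsilon$. We may therefore define $\rk\varphi$ as the limit of the ranks of the truncations.

\begin{lem}\label{lem:morph}
For morphisms between $H$-sets of finite size, $\rk$ is subadditive, the identity of $\ff[\Omega]$ has rank $|\Omega|$, and $\rk(\psi\circ\varphi)\leq\min\{\rk\varphi,\rk\psi\}$. If $\psi\circ\varphi=0$ and $\ff[\Omega]$ is the target of $\varphi$, then $\rk\varphi+\rk\psi\leq|\Omega|$.
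\end{lem}

\begin{proof}
The first two claims pass to the limit from matrices. For the others, first choose a truncation $\varphi'$ of $\varphi$. It involves finitely many group elements. Hence, for a sufficiently accurate truncation $\psi'$ of $\psi$, the composites $\psi'\circ\varphi'$ and $\psi\circ\varphi'$ agree outside a set of arbitrarily small size. Now (R2) gives the third claim.

For the last one, let $A$ and $B$ be the matrices of $\varphi'$ and $\psi'$. There is a diagonal $m\times m$ idempotent $e$ of rank at most $|\Omega|$ with $A=Ae$ and $B=eB$. Append the rows of $1-e$ to $A$. By (R2) and (R3) this increases the rank by $m-\rk e$, and it adds only zero rows to $AB$. So \eqref{eq:sylv} gives $\rk A+\rk B\leq\rk(AB)+\rk e$, and we pass to the limit.
\end{proof}

\subsection{Morse inequalities}
Assume that $H$ has a classifying space with $c_i<\infty$ cells in each dimension $i\leq k+1$. Let $\partial_i$ be the boundary matrices of its universal cover, with entries in $\ff[H]\subseteq R$.

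\begin{prop}\label{prop:morse}
Let $k\geq1$ and let $\Sigma$ be a complex over $X$ with $(k-1)$-connected fibers. Then
\[\alpha_k(\Sigma)\geq c_k-\rk\partial_k-\rk\partial_{k+1}.\]
If $\alpha_0(\Sigma),\dots,\alpha_k(\Sigma)$ are finite, then also
\[\sum_{i=0}^k(-1)^{k-i}\alpha_i(\Sigma)\geq\sum_{i=0}^k(-1)^{k-i}c_i-\rk\partial_{k+1}.\]
\end{prop}

\begin{proof}
Let $C$ be the chain complex of the universal cover, regarded as a constant family over $X$, and let $C'$ be the chain complex of $\Sigma$. In degree zero choose morphisms in both directions which send vertices to vertices. By the lifting property they extend to chain maps $u\colon C'\to C$ and $v\colon C\to C'$ in degrees at most $k$. Since the fibers of $C$ are acyclic, the lifting property also gives a homotopy $h$ such that
\[\mathrm{id}_{C_k}=u_k\circ v_k+\partial_{k+1}\circ h_k+h_{k-1}\circ\partial_k.\]
The first inequality is trivial if $\alpha_k(\Sigma)=\infty$, and otherwise it follows from Lemma \ref{lem:morph}.

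For the second, let $(K,\delta)$ be the mapping cone of $u$. The term $K_i=C_i\oplus C'_{i-1}$ has size $c_i+\alpha_{i-1}(\Sigma)$, where $\alpha_{-1}=0$. The fibers of $K$ are exact in degrees at most $k$. By the lifting property the identity of $K_i$ has the form $\delta_{i+1}\circ h'_i+h'_{i-1}\circ\delta_i$ for $i\leq k$. Since also $\delta_i\circ\delta_{i+1}=0$, Lemma \ref{lem:morph} gives $\rk\delta_i+\rk\delta_{i+1}=c_i+\alpha_{i-1}(\Sigma)$. Therefore
\[\sum_{i=0}^k(-1)^{k-i}\bigl(c_i+\alpha_{i-1}(\Sigma)\bigr)=\rk\delta_{k+1}\leq\rk\partial_{k+1}+\alpha_k(\Sigma),\]
where the last step comes from restricting $\delta_{k+1}$ to the two summands of $K_{k+1}$. This is the required inequality.
\end{proof}

\section{\texorpdfstring{$\ell^2$}{l2}-Betti numbers over a field and higher costs}

\subsection{Division rings and Novikov rings}\label{sec:reminders}
A subgroup $G$ of a right-angled Artin group is residually torsion-free nilpotent. By \cite{JZ} the ring $\ff[G]$ therefore embeds in a unique Hughes-free division ring of fractions $\cd_{\ff G}$. We need the following properties; see \cite{JZ,Gra,Fis}.
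\begin{itemize}
\item If $H\leq G$ has finite index, then $\cd_{\ff G}=\cd_{\ff H}\otimes_{\ff[H]}\ff[G]$. So ranks and dimensions are multiplied by the index under restriction to $H$.
\item If $\psi\colon G\to\bz$ is onto with kernel $N$, then $\cd_{\ff G}$ embeds, over $\ff[G]$, in the division ring $\cd_{\ff N}((t))$ of twisted Laurent series.
\end{itemize}
If $G$ has finite index in $\Gamma$, one sets
\[\beta_i(\Gamma;\ff):=\frac{\dim_{\cd_{\ff G}}H_i(G;\cd_{\ff G})}{[\Gamma:G]}.\]
This is independent of $G$, and for $\ff=\bq$ it is the usual $\ell^2$-Betti number. If $\Gamma$ is of type $F_{k+1}$, then $\chi_k(\Gamma;\ff)$ takes finitely many values as $\ff$ varies.

Let $\Lambda$ be a commutative ring and let $\psi\in H^1(G;\br)$ be nonzero. The \emph{Novikov ring} $\Nov_\Lambda(G,\psi)$ consists of the formal sums $\sum a_gg$ with finitely many nonzero terms in each set $\{\psi\leq c\}$. If $\psi$ maps onto $\bz$, then $\Nov_\ff(G,\psi)$ is a subring of $\cd_{\ff N}((t))$.

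Agol \cite{Agol} proved that right-angled Artin groups are virtually RFRS (residually finite rationally solvable), a property inherited by subgroups. In the rest of this section $G$ denotes a nontrivial finitely generated RFRS subgroup of a right-angled Artin group. Every infinite finitely generated virtually special group contains such a $G$ with finite index, and all finite index subgroups of $G$ have positive first Betti number. We use the following case of \cite[Theorem 5.2]{Kie}, which was extended from $\bq$ to all fields in \cite[Section 5]{Fis}.

\begin{thm}[Kielak, Fisher]\label{thm:KF}
Let $M$ be a finitely presented $\ff[G]$-module with $\cd_{\ff G}\otimes_{\ff[G]}M=0$. Then there are a finite index subgroup $H\leq G$ and an open set $U=-U$ in $H^1(H;\br)$, whose closure contains the image of $H^1(G;\br)$, such that $\Nov_\ff(H,\psi)\otimes_{\ff[H]}M=0$ for all nonzero $\psi\in U$.
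\end{thm}

\subsection{The lower bound}
For a matrix $A$ over $\ff[G]$ and a finite index subgroup $H$, let $A^H$ be the matrix of the same linear map over $\ff[H]$. The next lemma compares abstract ranks with the rank $\rk_\cd$ over the division ring. A comparison of the same kind, for ranks coming from local systems, appears in \cite[Corollary A.1]{Sing}.

\begin{lem}\label{lem:compare}
Given finitely many matrices over $\ff[G]$, there is a finite index subgroup $H\leq G$ with the following property. Let $H\curvearrowright(X,\mu)$ be a p.m.p.\ action which has every finite quotient of $H$ as a factor, and let $\rk$ be a rank function on $S(X,\ff)\rtimes H$ with $\rk(1_Y)=\mu(Y)$. Then $\rk A^H\leq[G:H]\rk_\cd A$ for each of the given matrices $A$.
\end{lem}

\begin{proof}
In each matrix choose a square submatrix of maximal size which is invertible over $\cd_{\ff G}$. Apply Theorem \ref{thm:KF} to the direct sum of the cokernels of these submatrices. The set $U$ is open and nonempty, and the Novikov ring is unchanged by positive rescaling. So we obtain $H$ and a surjection $\psi\colon H\to\bz$ such that the restrictions of the submatrices have one-sided inverses over $\Nov_\ff(H,\psi)$. These are two-sided inverses, because the Novikov ring lies in the division ring $\cd_{\ff N}((t))$, where $N=\ker\psi$.

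Let $A$ be one of the matrices and put $r:=[G:H]\rk_\cd A$. Then $A^H$ has rank $r$ over $\cd_{\ff N}((t))$, and it has an $r\times r$ submatrix which is invertible over the Novikov ring. The Schur complement of this submatrix must vanish. Hence $A^H=BC$ over the Novikov ring, where $B$ has $r$ columns. Multiplying $A^H$ on both sides by an element of $H$ does not change $\rk A^H$. So we may assume that $A^H$, $B$ and $C$ have entries in the subring $P$ of series supported in $\{\psi\geq0\}$.

Fix $j\geq1$. The group $H$ acts on $\bz/j$ through $\psi$, and there is a factor map $X\to\bz/j$. Let $e_0,\dots,e_{j-1}$ be the indicator functions of its fibers, so that $he_ih^{-1}=e_{i+\psi(h)}$ with indices modulo $j$. For $\psi(h)\geq0$ put
\[\tau(h):=\sum_{0\leq i<j-\psi(h)}he_i.\]
Then $\tau(1)=1$ and $\tau(hh')=\tau(h)\tau(h')$, and $\tau(h)=0$ if $\psi(h)\geq j$. So $\tau$ extends to a ring homomorphism $P\to S(X,\ff)\rtimes H$, and $\tau(A^H)=\tau(B)\tau(C)$ has rank at most $r$.

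Let $m$ be the number of columns of $A^H$, and let $c$ bound $\psi$ on the supports of its entries. For $j>c$ the matrix $A^H-\tau(A^H)$ is unchanged by right multiplication with $e_{j-c}+\dots+e_{j-1}$, so its rank is at most $mc/j$. Thus $\rk A^H\leq r+mc/j$, and we let $j$ tend to infinity.
\end{proof}

\begin{thm}\label{thm:lower}
Let $k\geq1$, let $\Gamma$ be an infinite virtually special group of type $F_{k+1}$, and let $\ff$ be a prime field. For every free p.m.p.\ action of $\Gamma$ on $(X,\mu)$ we have
\[\cost_k(\Gamma\curvearrowright X)\geq\chi_k(\Gamma;\ff).\]
Moreover, every complex $\Sigma$ over $X$ with $(k-1)$-connected fibers satisfies $\alpha_k(\Sigma)\geq\beta_k(\Gamma;\ff)$.
\end{thm}

\begin{proof}
Choose $G\leq\Gamma$ of finite index as above, and a classifying space for $G$ with $c_i<\infty$ cells in each dimension $i\leq k+1$. Let $r_i$ be the rank of its $i$-th boundary matrix over $\cd_{\ff G}$. By linear algebra over a division ring,
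\begin{equation}\label{eq:betti}
[\Gamma:G]\,\beta_k(\Gamma;\ff)=c_k-r_k-r_{k+1},\qquad[\Gamma:G]\,\chi_k(\Gamma;\ff)=\sum_{i=0}^k(-1)^{k-i}c_i-r_{k+1}.
\end{equation}
Let $H$ be given by Lemma \ref{lem:compare} for $\partial_k$ and $\partial_{k+1}$.

Let $\Sigma$ be a complex over $X$ with $(k-1)$-connected fibers. Restrict the action to $H$ and pull $\Sigma$ back to $X\times\widehat H$, where $\widehat H$ is the profinite completion. This multiplies each $\alpha_i(\Sigma)$ by $[\Gamma:H]$. Theorem \ref{thm:rank} provides a rank function for the new action. By Lemma \ref{lem:compare} it satisfies $\rk\partial_i^H\leq[G:H]r_i$ for $i=k,k+1$. Apply Proposition \ref{prop:morse} to the cover of the classifying space corresponding to $H$, which has $[G:H]c_i$ cells in dimension $i$. Dividing by $[\Gamma:H]$ and using \eqref{eq:betti} gives both claims.
\end{proof}

\subsection{The upper bound}
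Let $M$ be a finitely presented left $\bz[G]$-module, and let $d_\ff(M)$ be the dimension of $\cd_{\ff G}\otimes_{\bz[G]}M$. We show that the largest of these dimensions is, asymptotically, the number of generators of $M$ per unit of index.

Let $H\leq G$ have finite index. We call a nonzero class $\psi\in H^1(H;\br)$ \emph{$\Lambda$-good} if
\[\Nov_\Lambda(H,\psi)\otimes_{\bz[H]}M=\Nov_\Lambda(H,-\psi)\otimes_{\bz[H]}M=0.\]
Let $A$ be a presentation matrix of $M$ over $\bz[H]$. By truncating series in one direction and summing a geometric series in the other, we see that $\psi$ is $\Lambda$-good if and only if there are matrices $B_\pm$ over $\Lambda[H]$ such that $I-B_\pm A$ is supported in $\{\pm\psi>0\}$. We record four consequences.
\begin{itemize}
\item The $\Lambda$-good classes form an open cone.
\item A $\bq$-good class is $\bz[1/q]$-good for some integer $q\geq1$, and hence $\ff_p$-good for all $p\nmid q$.
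\item A good class stays good on a finite index subgroup $H'\leq H$, because $\Nov_\Lambda(H,\psi)=\Nov_\Lambda(H',\psi)\otimes_{\Lambda[H']}\Lambda[H]$.
\item If $\psi\colon H\to\bz$ is $\Lambda$-good, then $\Lambda\otimes M$ is finitely generated over $\Lambda[\ker\psi]$. Indeed the two matrix relations express each translate of a generator both by translates at higher levels of $\psi$ and by translates at lower levels, within a bounded range. So the translates in a bounded window of levels suffice.
\end{itemize}

\begin{lem}\label{lem:torsion}
Suppose that $d_\ff(M)=0$ for every prime field $\ff$. Then there is a finite set $W\subseteq M$ which generates $M$ over $\bz[H]$ for subgroups $H\leq G$ of arbitrarily large finite index.
\end{lem}

\begin{proof}
Theorem \ref{thm:KF} gives a $\bq$-good class on a finite index subgroup. It is $\bz[1/q]$-good for some $q$. Let $p$ divide $q$, and apply Theorem \ref{thm:KF} over $\ff_p$ to this subgroup. We obtain a smaller subgroup with $\ff_p$-good classes arbitrarily close to the restriction of the previous class. By openness one of them is still $\bz[1/q]$-good. We repeat this for all prime divisors of $q$, keeping the earlier properties, and then pass to a rational class. The result is a finite index subgroup $H_1$ and a surjection $\psi\colon H_1\to\bz$ which is good for $\bz[1/q]$ and for every $\ff_p$ with $p\mid q$.

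Choose a finite set $W\subseteq M$ which generates $M[1/q]$ over $\bz[1/q][\ker\psi]$, and which generates $M/pM$ over $\ff_p[\ker\psi]$ for each $p\mid q$. Let $H_j:=\psi^{-1}(j\bz)$ and $Q:=M/\bz[H_j]W$. Then $Q$ is a finitely generated $\bz[H_j]$-module with $Q[1/q]=0$, so it is killed by a power of $q$. On the other hand $Q=pQ$ for every $p\mid q$. Hence $Q=0$ for every $j$.
\end{proof}

\begin{lem}\label{lem:swan}
Put $d:=\max_\ff d_\ff(M)$. There is a submodule $M_0\subseteq M$, generated by at most $d+1$ elements, such that $d_\ff(M/M_0)=0$ for every prime field $\ff$.
\end{lem}

\begin{proof}
We first claim that $d_{\ff_p}(M)\leq d_\bq(M)$ for all but finitely many $p$. Divide $M$ by $d_\bq(M)$ elements which span $\cd_{\bq G}\otimes M$. The quotient has a $\bq$-good integral class on a finite index subgroup, and this class is $\ff_p$-good for almost all $p$. The Novikov ring and the Hughes-free division ring lie in a common division ring, so $d_{\ff_p}$ of the quotient is zero for these $p$. This proves the claim.

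We now follow the induction of Forster and Swan \cite{Swa}. Let $w(M)$ be the maximum of the numbers $d_{\ff_p}(M)$ and, if $d_\bq(M)>0$, of $d_\bq(M)+1$. Then $w(M)\leq d+1$. It is enough to show that if $w(M)>0$, then some $x\in M$ satisfies $w(M/\bz[G]x)<w(M)$.

Let $P$ be the finite set of primes with $d_{\ff_p}(M)>d_\bq(M)$. By the Chinese remainder theorem there is an $x$ with nonzero image in $\cd_{\ff_pG}\otimes M$ for every $p\in P$. If $d_\bq(M)>0$, we can also make its image in $\cd_{\bq G}\otimes M$ nonzero, by adding an element of $(\prod_{p\in P}p)M$ if necessary. Dividing by $x$ lowers each of these dimensions by one. For $p\notin P$ we already have $d_{\ff_p}(M)\leq d_\bq(M)\leq w(M)-1$. So $w$ decreases.
\end{proof}

\begin{prop}\label{prop:gen}
For every $\varepsilon>0$ there is a finite index subgroup $H\leq G$ such that $M$ is generated over $\bz[H]$ by at most $(\max_\ff d_\ff(M)+\varepsilon)[G:H]$ elements.
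\end{prop}

\begin{proof}
Put $d:=\max_\ff d_\ff(M)$ and choose $G'\leq G$ of finite index $n>2/\varepsilon$. Lemma \ref{lem:swan}, applied over $G'$, gives a $\bz[G']$-submodule $M_0$ with at most $dn+1$ generators. Apply Lemma \ref{lem:torsion} over $G'$ to $M/M_0$. For the resulting subgroups $H$, the module $M$ has at most $(dn+1)[G':H]+\#W$ generators over $\bz[H]$. This is small enough once the index of $H$ is large.
\end{proof}

\begin{thm}\label{thm:equality}
Let $k\geq3$ and let $\Gamma$ be an infinite virtually special group of type $F_{k+1}$. Then
\[\cost_k(\Gamma)=\cost_k(\Gamma\curvearrowright\widehat\Gamma)=\max_\ff\chi_k(\Gamma;\ff).\]
\end{thm}

\begin{proof}
The group $\Gamma$ is residually finite, so it acts freely on $\widehat\Gamma$. By Theorem \ref{thm:lower} we only have to bound the $k$-cost of this action from above.

Take $G$ and its classifying space $K$ as in the proof of that theorem, and let $M:=\coker\partial_{k+1}$, with integer coefficients. The module $M$ is isomorphic to the module of $(k-1)$-cycles of the universal cover. Since $k\geq3$, the skeleton $K^{(k-1)}$ has fundamental group $G$, and the Hurewicz theorem gives $M\cong\pi_{k-1}(K^{(k-1)})$. We also have $d_\ff(M)=c_k-r_{k+1}$, where $r_{k+1}$ is computed over $\cd_{\ff G}$.

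Let $H$ be given by Proposition \ref{prop:gen}. To the corresponding cover of $K^{(k-1)}$ attach one $k$-cell for each generator of $M$ over $\bz[H]$. We get a finite $k$-dimensional complex with fundamental group $H$ and $(k-1)$-connected universal cover. It is homotopy equivalent to a finite simplicial complex $Z$ of dimension at most $k$, by \cite[Theorem 2C.5]{Hat}. By \eqref{eq:betti}, its Euler characteristic satisfies
\[\frac{(-1)^k\chi(Z)}{[\Gamma:H]}\leq\max_\ff\chi_k(\Gamma;\ff)+\varepsilon.\]

The components of $\Gamma\times_H\widetilde Z$ are indexed by $\Gamma/H$. For $x\in\widehat\Gamma$ let $\Sigma_x$ be the component indexed by the image of $x$. This is a complex over $\widehat\Gamma$ with $(k-1)$-connected fibers, and $\alpha_i(\Sigma)$ is the number of $i$-simplices of $Z$ divided by $[\Gamma:H]$. Its alternating sum is the left-hand side above, and $\varepsilon$ is arbitrary.
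\end{proof}

\section{Examples}

The groups below are those whose homology growth was computed in \cite{AOS21,AOS24}. We include the short calculations of their $\ell^2$-Betti numbers.

\begin{crl}\label{crl:raag}
Let $k\geq2$ and $r\geq1$, and let $p$ be a prime. Let $L$ be a finite flag complex whose only nonzero reduced integral homology group is $\widetilde H_{k-1}(L)=(\bz/p)^r$. Then all the $\ell^2$-Betti numbers of $A_L$ vanish and $\cost_k(A_L)\geq r$. If $k\geq3$, then $\cost_k(A_L)=r$.
\end{crl}

For example, $L$ can be the barycentric subdivision of a triangulated wedge of $r$ Moore spaces.

\begin{proof}
We recall the computation of \cite{DL,FHL}. The Salvetti complex of $A_L$ is a finite classifying space. It has one cell $e_\sigma$ of dimension $\#\sigma$ for each set $\sigma$ of pairwise adjacent vertices, including the empty set. The boundary is
\[\partial e_\sigma=\sum_{v\in\sigma}\pm(v-1)e_{\sigma\setminus\{v\}},\]
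with the simplicial signs. Over $\cd_{\ff A_L}$ we can use the basis $\prod_{v\in\sigma}(v-1)^{-1}e_\sigma$. In this basis the complex is the augmented simplicial chain complex of $L$, shifted by one. So $\beta_i(A_L;\ff)=\dim\widetilde H_{i-1}(L;\ff)$.

For $\ff\neq\ff_p$ all these numbers vanish. For $\ff=\ff_p$ they equal $r$ when $i\in\{k,k+1\}$ and vanish otherwise. Hence $\max_\ff\chi_k(A_L;\ff)=r$, and Theorems \ref{thm:lower} and \ref{thm:equality} apply.
\end{proof}

Now let $L$ be a flag triangulation of the real projective plane without induced squares, as constructed by Dranishnikov \cite{Dra}, and let $V$ be its vertex set. Let $\Gamma_m$ be the quotient of $A_L$ by the relations $v^m=1$ for $v\in V$. This graph product is hyperbolic \cite{Mei}. It is virtually special, since the kernel of $\Gamma_m\to(\bz/m)^V$ embeds in $A_L$ \cite{Kim}.

\begin{crl}\label{crl:hyp}
If $m>\#V$, then $\Gamma_m$ has rational cohomological dimension at most $2$ and ergodic dimension $3$, and
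\[\cost_2(\Gamma_m)\geq\beta_2(\Gamma_m)-\beta_1(\Gamma_m)+\beta_0(\Gamma_m)+1-\frac{\#V}{m}.\]
\end{crl}

\begin{proof}
Write $\Gamma:=\Gamma_m$. It acts properly and cocompactly on the Davis realization $\Delta$ of a right-angled building, which is a contractible $3$-dimensional simplicial complex \cite{Dav}. The chambers of $\Delta$ are indexed by $\Gamma$, and each is the cone on the barycentric subdivision of $L$. The base of this cone is the union of the dual $2$-cells $K_v$, for $v\in V$. The chambers in a coset of $\langle v\rangle$ share their face $K_v$.

Let $\Delta'$ be the union of the bases of the chambers. Then $\Delta$ is obtained from $\Delta'$ by coning off copies of the rationally acyclic space $L$. So $\Delta'$ is a rationally acyclic $2$-complex with a proper action of $\Gamma$. This bounds the rational cohomological dimension, and it shows that $\beta_3(\Gamma)=0$.

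Modulo $2$, the boundary of the sum of the $3$-simplices of a chamber is the sum of its faces $K_v$. Hence the chambers span a direct summand $\ff_2[\Gamma]$ of the module of $3$-chains, on which the boundary factors through
\[\ff_2[\Gamma]\longrightarrow\bigoplus_{v\in V}\ff_2[\Gamma/\langle v\rangle].\]
Over a torsion-free subgroup of finite index $n$, these two modules are free of ranks $n$ and $n\,\#V/m$. Tensoring with the division ring gives $\beta_3(\Gamma;\ff_2)\geq1-\#V/m>0$.

By Theorem \ref{thm:lower}, every complex with contractible fibers over a free p.m.p.\ action has $\alpha_3>0$. The constant family $\Delta$ has dimension $3$, so the ergodic dimension is $3$. Finally, over any field the alternating sum of all the $\beta_i(\Gamma;\ff)$ is the Euler characteristic of $\Gamma$. Therefore $\chi_2(\Gamma;\ff_2)=\chi_2(\Gamma;\bq)+\beta_3(\Gamma;\ff_2)$, and the last claim also follows from Theorem \ref{thm:lower}.
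\end{proof}

\end{document}
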